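\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{A gap in Weyl's law for groups not of congruence type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Selberg and Huxley showed that the continuous spectrum of a congruence group with $\kappa$ cusps contributes asymptotically $(\kappa/\pi)T\log T$ to Weyl's law. Phillips and Sarnak (1985) predicted a much larger contribution for a generic group. We prove that Selberg's asymptotic formula holds for a cofinite Fuchsian group if and only if the group lies, up to conjugation, in a congruence group with the same number of cusps. For every other group the constant $\kappa$ increases to at least $\kappa+\delta$ along a sequence of $T$, and for all large $T$ if the traces are algebraic. At these heights a positive proportion of the resonances lie a fixed distance to the right of $\re s=1/4$. For all non-arithmetic Hecke triangle groups one can take $\delta=10^{-4}$. The proof rests on correlations of the lengths of geodesics joining two cusps.
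\end{abstract}

\section{Introduction}

The Selberg trace formula ties the eigenvalues of a hyperbolic surface to the lengths of its geodesics, and arithmetic is expected to be visible on both sides. Much is known about the lengths. For congruence groups, Bogomolny--Leyvraz--Schmit \cite{BLS}, Peter \cite{Pe} and Hashimoto \cite{Ha} expressed the correlations of their multiplicities as Euler products. Conversely, well spaced traces force arithmeticity \cite{GL,Bo}. Behind this work is the belief that the eigenvalues of congruence groups behave differently from those of other groups. This has been hard to establish for any individual non-arithmetic group.

For a surface with cusps, the first statistic to consider is the number of eigenvalues. For congruence groups the scattering determinant is a quotient of Dirichlet $L$-functions \cite{Hu}, so the continuous spectrum affects only the second term in Weyl's law. Phillips and Sarnak \cite{PS} found that cusp forms tend to dissolve under deformation, and conjectured that a generic group has few of them. Wolpert \cite{Wo} and Luo \cite{Lu} proved results of this kind under hypotheses on eigenvalue multiplicities, and Hillairet--Judge \cite{HJ} treated generic triangles. These arguments use deformations. They do not apply to a given group, or to a rigid one such as a Hecke triangle group. The closest result known to us for an arbitrary group is Selberg's work on the poles of Eisenstein series \cite{Se} (see also \cite{Ke}). It implies that the continuous spectrum always contributes asymptotically at least as much as in the congruence case.

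In this paper we determine when equality holds, and show that otherwise there is a gap. We use the geodesics joining two cusps in place of the closed ones. Their lengths are the exponents in the Fourier coefficients of the Eisenstein series. The functional equation of the $m$-th coefficient contains the factor $m^{1-2s}$, and we average it over $m$ of size a small power of $T$. If the continuous spectrum is as small as possible, a convexity argument forces many pairs of exponentiated lengths to have rational ratios of small height. We then show that correlations of this strength occur only in the congruence case.

\medskip
\noindent{\bf Notations and the main result.}
Let $\Gam\ni-I$ be a discrete subgroup of $\SL(\bR)$ with finite covolume $V$ and $\kappa\geq1$ cusps. Let $k_\Gam:=\bQ(\tr^2\gam:\gam\in\Gam)$ be its invariant trace field. Denote by $\Phi(s)$ the scattering matrix, and put $\varphi:=\det\Phi$ and
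\[
M_\Gam(T):=-\frac1{4\pi}\int_{-T}^{T}\frac{\varphi'}{\varphi}\Big(\frac12+it\Big)\,dt .
\]
If $N_\Gam(T)$ counts the eigenvalues up to $1/4+T^2$, then (see \cite{Iw})
\begin{equation}\label{weyl}
N_\Gam(T)+M_\Gam(T)=\frac{V}{4\pi}T^2-\frac{\kappa}{\pi}T\log T+O(T).
\end{equation}
We say that $\Gam$ is \emph{of congruence type} if a conjugate of $\Gam$ lies in a lattice which contains a principal congruence subgroup $\Gam(N)$ and also has $\kappa$ cusps. Such a group has essentially the same Eisenstein series as that lattice, but need not itself be a congruence group \cite{Ve}.

\begin{thm}\label{main}
We have
\begin{equation}\label{asym}
M_\Gam(T)\sim\frac{\kappa}{\pi}T\log T\qquad(T\to\infty)
\end{equation}
if and only if $\Gam$ is of congruence type. If it is not, there is $\delta>0$ such that
\begin{equation}\label{gap}
M_\Gam(T)\geq\frac{\kappa+\delta}{\pi}T\log T
\end{equation}
for arbitrarily large $T$. If in addition the traces of $\Gam$ are algebraic, \eqref{gap} holds for all large $T$. If $k_\Gam$ is a number field other than $\bQ$, one can take $\delta=10^{-4}$.
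\end{thm}

By \eqref{weyl}, the groups of congruence type are exactly those with
\[
N_\Gam(T)=\frac{V}{4\pi}T^2-\Big(\frac{2\kappa}{\pi}+o(1)\Big)T\log T .
\]
We stress that \eqref{gap} is far from the order $T^2$ expected for generic groups, and that we prove nothing about eigenvalue spacings.

The resonances are the poles of $\varphi$ in $\re s<1/2$. For $\SL(\bZ)$ the Riemann hypothesis places them on $\re s=1/4$.

\begin{cor}\label{cor}
If $\Gam$ is not of congruence type, there is $\delta'>0$ with the following property. For all large $T$ satisfying \eqref{gap}, a proportion at least $\delta'$ of the resonances with $|\im s|\leq T$ have $\re s>1/4+\delta'$.
\end{cor}

Implied constants may depend on $\Gam$. The letter $K$ denotes a large constant which may change from line to line, and $e(u):=e^{2\pi iu}$.

\section{Length spectra between cusps}

In this section we describe the Eisenstein series by vectors in the plane and prove the counting results that we need.

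\subsection{Vectors and Eisenstein series}

Write $x\wedge x':=\det(x,x')$ and $\be:=(1,0)^{t}$. We may assume that $\infty$ is a cusp whose stabilizer is generated by $\pm U$, where $U:=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For each of the $\kappa$ cusps $\fa$ choose a vector $x_\fa\neq0$ on the corresponding line in $\bR^2$, with $x_\infty=\be$. Its stabilizer is generated by $v\mapsto v+n_\fa(x_\fa\wedge v)x_\fa$ for some $n_\fa>0$. Put $\Lam_\fa:=\Gam x_\fa$ and $\Lam:=\bigcup_\fa\Lam_\fa$, and let $\Lam(Y):=\{x\in\Lam:|x|\leq Y\}$.

Let $\cX$ be the set of $x=(d,c)^t\in\Lam$ with $c>0$, taken modulo $U$. Put $c_x:=c$ and $\xi_x:=d/c\in\bR/\bZ$. The geodesic from $\infty$ to $\xi_x$ has length $2\log c_x$ when measured between suitable horocycles.

Two vectors $x'\neq\pm x$ of $\Lam$ satisfy $|x\wedge x'|\gg1$. Hence $\#\Lam(Y)\ll Y^2$, and
\begin{equation}\label{spacing}
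\text{the points $\xi_x$ with $c_x\leq X$ are $\gg X^{-2}$ apart.}
\end{equation}
For each $\fa$, the number of such points coming from $\Lam_\fa$ is asymptotic to a positive multiple of $X^2$.

Let $(\epsilon_\fa)$ be the standard basis of $\bC^\kappa$ and put $b(x):=n_\fa^{-1/2}\epsilon_\fa$ for $x\in\Lam_\fa$. We use the variable $z=s-1/2=\sigma+it$. The Eisenstein series satisfy
\[
n_\fa^{z}E_\fa(\tau,s)=n_\fa^{-1/2}\sum_{\pm(d,c)^t\in\Lam_\fa}\frac{(\im\tau)^s}{|c\tau-d|^{2s}} .
\]
Their Fourier coefficients at $\infty$ are therefore given by
\[
Z(m,z):=\sum_{x\in\cX}b(x)\,e(-m\xi_x)\,c_x^{-1-2z}\qquad(\sigma>1/2).
\]
For $m\geq1$, the functional equation of the Eisenstein series \cite[Ch.~3, 6]{Iw} reads
\begin{equation}\label{fe}
Z(m,z)=m^{-2z}\,\Psi(z)\,Z(m,-z),
\end{equation}
where, with $\mathbf n:=\mathrm{diag}(n_\fa)$,
\[
\Psi(z):=\pi^{-2z}\frac{\Gamma(\frac12+z)}{\Gamma(\frac12-z)}\,\mathbf n^z\Phi(\tfrac12+z)\,\mathbf n^z .
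\]
The matrix $\Psi(z)$ is symmetric, and $\Psi(it)$ is unitary. So the time delay matrix $Q(t):=-\Psi(it)^{-1}\Psi'(it)$ is Hermitian. By Stirling's formula,
\begin{equation}\label{trQ}
-\frac{\varphi'}{\varphi}\Big(\frac12+it\Big)=2\kappa\log(2+|t|)+\tr Q(t)+O(1).
\end{equation}

Both $Z(m,z)$ and $\Psi(z)$ are holomorphic near every point with $\sigma\geq0$ and $t\neq0$. The Maass--Selberg relations give
\begin{equation}\label{Qlow}
Q(t)\geq-2\log(2+|t|)-O(1).
\end{equation}
For $0<\sigma\leq1$, $|t|\geq2$ and $m\geq 1$ they also give
\begin{equation}\label{growth}
\|\Psi(z)\|\ll|t|^2,\qquad\|Z(m,z)\|\ll(m|t|)^K/\sigma .
\end{equation}
For the last bound, note that the truncated Eisenstein series has $L^2$-norm $O(\sigma^{-1/2})$, and unfold its inner product with the Poincar\'e series $\sum(\im\gam\tau)^{\bar s+2}e(m\gam\tau)$.

The next lemma is due to Selberg \cite{Se}.

\begin{lem}\label{selberg}
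We have $\int_{T/\log T}^{T}\|\Psi(\frac14+it)\|^2dt\ll T(\log T)^2$.
\end{lem}

\begin{proof}
Up to a bounded factor, each entry is the value at $s=3/4+it$ of a series $\sum a_cc^{-2s}$ with $a_c\geq0$. This series is $O((1+|t|)^{1/2})$ on $\re s=1/2$. Shifting Mellin integrals to that line, we may truncate it smoothly at $c\ll T$ with an error $O(1)$. In the same way, a smooth piece $D_X(t)$ with $c\asymp X$ satisfies
\[
D_X(t)\ll X^{1/2}(1+|t|)^{-1}+X^{-1/2}(1+|t|)^{1/2}.
\]
Thus $\int_{-X}^X|D_X|^2\ll X$. As $a_c\geq0$, the majorant principle gives the same bound on every interval of length $2X$. Hence $\int_0^T|D_X|^2\ll T$, and there are $O(\log T)$ pieces.
\end{proof}

\subsection{Counting in balls}

The following is a case of Veech's unfolding for pairs of vectors (compare \cite{BF}).

\begin{lem}\label{pairs}
For $0<R\ll1\ll X$, the number of non-parallel $x,x'\in\Lam$ with $|x|\asymp X$ and $|x-x'|\leq R$ is $O(X^2R^2)$.
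\end{lem}

\begin{proof}
Up to constants, the conditions are preserved by all $g^{-1}$ with $g$ in a fixed small neighbourhood of $I$. So it suffices to bound the integral over $\Gam\backslash\SL(\bR)$ of the same count for $g^{-1}\Lam$. We unfold it over the $\Gam$-orbits of pairs.

Consider an orbit with $|x\wedge x'|=\Delta$. It contributes only if $\Delta\ll XR$. Haar measure is $du\,dr$, where $u=g^{-1}x$ and $g^{-1}x'=u_0+r\Delta u$, with $u_0$ depending only on $u$. So the contribution is $\ll X^2\cdot R/(\Delta X)$. There are $O(D^2)$ orbits with $\Delta\leq D$, and $\Delta\gg1$. Hence $\sum1/\Delta\ll XR$.
\end{proof}

We also need the standard use of a spectral gap in lattice point counting (compare \cite{GN}).

\begin{lem}\label{spgap}
Let $\pi$ be a unitary representation of a lattice $\Gam_0\subset\SL(\bR)$ without almost invariant vectors. There is $a>0$ such that
\[
\Big\|\sum_{\gam\in\Gam_0}F(\gam)\pi(\gam)\Big\|\ll Y^{2-a}
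\]
whenever $F\ll1$ is supported in $\|g\|\leq Y$ and satisfies $F(g_1gg_2)-F(g)\ll\|g_1-I\|+\|g_2-I\|$. In particular, if $\pi=\ell^2(\Omega)$ for a $\Gam_0$-set $\Omega$, then uniformly in $S,S'\in\Omega$,
\begin{equation}\label{coset}
\#\{\gam\in\Gam_0:\|\gam\|\leq Y,\ \gam S=S'\}\ll Y^{2-a}.
\end{equation}
\end{lem}

\begin{proof}
Since $L^2_0(\Gam_0\backslash\SL(\bR))$ has a spectral gap, the induced representation $\Pi$ has no almost invariant vectors \cite[III.1.11]{Ma}. By the classification of the unitary dual, $\Pi$ is strongly $L^p$ for some finite $p$. Hence $\|\Pi(F)\|\ll Y^{2-4a}$ for some $a>0$ (see \cite{GN}).

Apply this to vectors of $\Pi$ which are constant on the $\varepsilon$-ball about $I$ and vanish off its $\Gam_0$-translates. We obtain the bound $\varepsilon^{-3}Y^{2-4a}$ for the sum in which $F$ is averaged on both sides over that ball. Removing the average costs $O(\varepsilon Y^2)$. Take $\varepsilon=Y^{-a}$.
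\end{proof}

\begin{lem}\label{triples}
Let $\Gam_0$ have finite index in $\Gam$, let $Y$ be large and let $2\leq N\leq Y$. Suppose that $E\subset\Lam(Y)$ has at least $Y^2/N$ elements. Then there are pairwise non-parallel $y_1,y_2,y_3\in\Lam(N^{O(1)})$ such that at least $Y^2N^{-O(1)}$ elements $\gam\in\Gam_0$ satisfy $\|\gam\|\leq YN^{O(1)}$ and $\gam y_1,\gam y_2,\gam y_3\in E$.
\end{lem}

\begin{proof}
Order $E$ by argument. Half of the consecutive triples span an angle $O(N/Y^2)$, so their mutual determinants are $O(N)$.

Modulo $\Gam_0$, there are $O(1)$ choices for the first vector of such a triple. Modulo its stabilizer, the second vector has norm $O(N)$. The third then has norm $O(N^2)$. So these triples lie in $N^{O(1)}$ orbits, and we take the most frequent one. The bound for $\|\gam\|$ follows from $|\gam y_i|\leq Y$ and $|y_1\wedge y_2|\gg1$.
\end{proof}

\subsection{Length spectra for groups not of congruence type}\label{three}

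There are three cases, and we prove one lemma for each. The first concerns $k_\Gam\neq\bQ$.

\begin{lem}\label{cross}
Let $\bF\subset\bR$ be a field which does not contain $k_\Gam$. Then all but $o(Y^8)$ quadruples in $\Lam(Y)^4$ have distinct directions whose cross ratio is not in $\bF$.
\end{lem}

\begin{proof}
An \emph{$\bF$-line} is an image of $\mathbb P^1(\bF)$ under $\mathrm{PGL}_2(\bR)$. Three distinct points lie on a unique $\bF$-line. Let $\Omega$ be the set of $\bF$-lines containing three cusps. It suffices to show that any $S\in\Omega$ contains the directions of only $o(Y^2)$ vectors of $\Lam(Y)$, uniformly in $S$. If this fails, Lemma \ref{triples} with bounded $N$ gives $S'\in\Omega$ and $\gg Y^2$ elements $\gam$ of norm $O(Y)$ with $\gam S'=S$. By \eqref{coset}, it remains to show that $\ell^2(\Omega)$ has no almost invariant vectors.

An element fixing an $\bF$-line has $\tr^2\gam\in\bF$, so $\Gam$ has no fixed point in $\Omega$. Suppose that a non-elementary subgroup fixes both $\mathbb P^1(\bF)$ and $g\mathbb P^1(\bF)$. The $\bF$-algebra generated by the squares of its elements equals both $M_2(\bF)$ and $gM_2(\bF)g^{-1}$. By the Skolem--Noether theorem, the two lines coincide. So pairs of distinct points of $\Omega$ have amenable stabilizers. It follows that the off-diagonal part of $\ell^2(\Omega\times\Omega)$ has no almost invariant vectors.

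Now let $f_j$ be almost invariant unit vectors. Then $f_j\otimes f_j$ concentrates on the diagonal, that is, $\sum_S|f_j(S)|^4\to1$. So $f_j$ concentrates at one point. For large $j$ this point is fixed by a finite generating set of $\Gam$, a contradiction.
\end{proof}

Now let $k_\Gam=\bQ$. The invariant quaternion algebra is $M_2(\bQ)$, because $\Gam$ has a cusp. We may therefore assume that $\Gam\subset\bR^\times\mathrm{GL}_2(\bQ)$ and that $\Gam_0:=\Gam\cap\SL(\bQ)$ has finite index, keeping the normalization at $\infty$. Moreover, $\Gam$ is arithmetic if and only if $\Gam_0$ has integral traces \cite{Ta}. In the non-arithmetic case we take $x_\fa\in\bQ^2$.

\begin{lem}\label{progression}
Let $k_\Gam=\bQ$ and let $\Gam$ be non-arithmetic. There is $a>0$ such that, for all real $\rho\geq X^{-a}$,
\[
\#\{x\in\cX:X\leq c_x<2X,\ c_x\in\rho\bZ\}\ll X^{2-a}.
\]
\end{lem}

\begin{proof}
Let $\Omega$ be the set of lattices in $\bQ^2$. For some prime $p$, the group $\Gam_0$ is unbounded in $\SL(\bQ_p)$, and $\Omega$ maps equivariantly to the Bruhat--Tits tree. Almost invariant vectors in $\ell^2(\Omega)$ would give an invariant probability measure on the union of the vertices and $\mathbb P^1(\bQ_p)$. Mass on the vertices gives a bounded orbit. Mass on $\mathbb P^1(\bQ_p)$ gives, by Furstenberg's lemma, an invariant set of at most two points. Both are impossible, so \eqref{coset} holds with some exponent $a_0>0$.

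Put $N=X^a$ and suppose that there are at least $X^2/N$ vectors as in the statement. Represent them with $0\leq d<c$. Lemma \ref{triples} gives $y_1,y_2$ and $X^2N^{-O(1)}$ elements $\gam\in\Gam_0$ of norm at most $XN^{O(1)}$ such that $\gam^{-1}\be$ lies in the lattice
\[
\mathcal L:=\{v\in\bR^2:v\wedge y_1,\ v\wedge y_2\in\rho\bZ\}.
\]
We have $|\gam^{-1}\be|\geq X/|y_1|$. So only $N^{O(1)}$ of the elements $U^k\gam$ obey the norm bound, and there are $X^2N^{-O(1)}$ distinct vectors $\gam^{-1}\be$.

Apply Lemma \ref{triples} to these vectors. We obtain $\mathcal L_0=\bZ y_1'+\bZ y_2'\in\Omega$ and $X^2N^{-O(1)}$ elements $\gam\in\Gam_0$ of norm at most $XN^{O(1)}$ with $\gam\mathcal L_0\subset\mathcal L$. The index is $|y_1\wedge y_2||y_1'\wedge y_2'|\rho^{-2}\leq N^{O(1)}$, so $\gam\mathcal L_0$ takes $N^{O(1)}$ values. Now \eqref{coset} gives $X^2N^{-O(1)}\ll X^{2-a_0}$. This is false for large $X$ if $a$ is small.
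\end{proof}

Finally let $\Gam$ be arithmetic, hence commensurable with $\SL(\bZ)$. The groups $\Gam(q)$ define a group topology on the commensurator. The closure $\bar\Gam=\bigcap_q\Gam\,\Gam(q)$ is a lattice containing some $\Gam(N)$, and
\begin{equation}\label{closure}
\bar\Gam=\Gam\,\Gam(Nq)\qquad\text{for all }q\geq1.
\end{equation}
Choose the $x_\fa$ so that $\Lam$ is a union of $\bar\Gam$-orbits of rational vectors. Then $\Lam$ lies in finitely many dilates of the set $\bZ^2_{\rm prim}$ of primitive integer vectors.

For each $\bar\Gam$-orbit, form the vector $\sum n_\fa^{1/2}\epsilon_\fa$, summed over the $\Lam_\fa$ in that orbit. Let $W_0$ be the span of these vectors. The corresponding sums $\sum n_\fa^{s}E_\fa$ are the Eisenstein series of $\bar\Gam$, up to normalization. By their functional equation, $\Psi(z)$ preserves $W_0$ and acts on it as the matrix $\Psi(z)$ of $\bar\Gam$, up to a constant change of basis. Being symmetric, $\Psi(z)$ also preserves $W:=W_0^\perp$. This splitting exists for any finite index inclusion of lattices.

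If $\Gam$ is not of congruence type, then $W\neq0$. Let $b_W(x)$ be the projection of $b(x)$ to $W$. Then \eqref{fe} remains true with $b_W$ in place of $b$.

\begin{lem}\label{periodic}
Let $\Gam$ be arithmetic. There is $0<a<1$ such that, for fixed $w\in C_c^\infty(0,\infty)$ and every $\psi:\Lam\to\bC$ which is bounded by $1$ and invariant under $U$ and $\Gam(Nq)$,
\[
\sum_{x\in\cX}b_W(x)\psi(x)w(c_x/X)\ll q^2X^{2-a}.
\]
\end{lem}

\begin{proof}
Split $\Lam$ into finitely many orbits $\Gam(N)x_0$, and insert smooth partitions of unity for $U$ and for the stabilizer of $x_0$. Each orbit gives a sum
\[
\sum_{\gam\in\Gam(N)}F(\gam)\,b_W(\gam x_0)\psi(\gam x_0),
\]
with $F$ as in Lemma \ref{spgap} and $Y\asymp X$.

The function $\gam\mapsto b_W(\gam x_0)$ lives on $\Gam\backslash\bar\Gam$. It has mean zero, because the number of cosets with $\gam x_0\in\Lam_\fa$ is proportional to $n_\fa$. So each coordinate of $b_W(\gam x_0)\psi(\gam x_0)$ is a matrix coefficient of
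\[
\pi:=\bigoplus_q\ell^2_0(\Gam\backslash\bar\Gam)\otimes\ell^2\big(\Gam(Nq)\backslash\Gam(N)\big),
\]
for two vectors whose norms have product $O(q^{3/2})$.

By \eqref{closure}, $\pi$ has no $\Gam(N)$-invariant vector. A normal subgroup $\Gam_1$ of finite index in $\Gam(N)$ acts trivially on the first factor. Selberg's $3/16$ theorem gives property $(\tau)$ for the congruence quotients, and this property passes to subgroups of finite index. So almost invariant vectors are close to $\Gam_1$-invariant ones. Averaging over $\Gam(N)/\Gam_1$ shows that there are none. Lemma \ref{spgap} now applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Description of the excess in $M_\Gam(T)$}

For large $T$ put $H:=T/\log T$. For $H\leq T_0\leq T-H$ define the mean
\[
\langle f\rangle:=\int_{T_0}^{T_0+H}f(t)\,\omega(t)\,dt,\qquad\omega(t):=\frac{\pi}{2H}\sin\frac{\pi(t-T_0)}{H}.
\]
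All estimates below are uniform in $T_0$. Let $\lambda_{\min}(t)$ and $\lambda_{\max}(t)$ be the extreme eigenvalues of $Q(t)$.

\begin{thm}\label{delay}
\begin{enumerate}
\item[(1)] For every $\Gam$ we have $\langle\lambda_{\min}\rangle\geq-O(\log\log T)$.
\item[(2)] If $\Gam$ is not of congruence type, there is $\eta>0$ such that, for arbitrarily large $T$ and all $T_0$,
\[
\langle\lambda_{\max}\rangle\geq\eta\log T .
\]
This holds for all large $T$ if $k_\Gam$ is a number field. If moreover $k_\Gam\neq\bQ$, one can take $\eta=1/4000$.
\end{enumerate}
\end{thm}

\noindent{\it Proof that Theorem \ref{delay} implies Theorem \ref{main} and Corollary \ref{cor}.}
Let $\Gam$ not be of congruence type. We have $\tr Q\geq\lambda_{\max}+(\kappa-1)\lambda_{\min}$, so \eqref{trQ} gives
\[
\langle-\varphi'/\varphi\rangle\geq(2\kappa+\eta-o(1))\log T .
\]
Integrate over $T_0$. Each $t$ receives total weight at most $1$, and $-\varphi'/\varphi$ is bounded below by \eqref{Qlow}. Hence $2\pi M_\Gam(T)\geq(2\kappa+\eta-o(1))T\log T$. This is \eqref{gap} for any $\delta<\eta/2$.

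For $\pm\Gam(N)$, the formula \eqref{asym} follows from \cite{Hu}. It says that $\int_0^T\tr Q=o(T\log T)$. By (1), \eqref{Qlow} and the same integration, the trace of each diagonal block of $Q$ has integral at least $-o(T\log T)$. So each of these integrals is $o(T\log T)$. By the splitting in \S\ref{three}, \eqref{asym} holds for every lattice containing $\pm\Gam(N)$. It then holds for every subgroup of finite index with the same number of cusps.

Finally, Selberg \cite{Se} (see also \cite{Ke}) proved that there are $2M_\Gam(T)+O(T)$ resonances with $|\im s|\leq T$, and that the sum of $1/2-\re s$ over them is $(\kappa/2\pi)T\log T+O(T)$. So at most
\[
\big((1-4\delta')^{-1}+o(1)\big)\frac{2\kappa}{\pi}T\log T
\]
of them have $\re s\leq1/4+\delta'$. Comparing with \eqref{gap} gives the corollary for small $\delta'$. \qed

\subsection{Convexity of means}

We use a local form of the classical convexity theorem for means of subharmonic functions. Put $\nu:=\pi/H$. Let $v$ be subharmonic near the half-strip $\sigma\geq0$, $T_0\leq t\leq T_0+H$. Put $J_v(\sigma):=\langle v(\sigma+it)\rangle$, and let $J_v'$ be its right derivative.

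\begin{lem}\label{convex}
Suppose that $v\leq K\log(T/\sigma)$ for $0<\sigma\leq1$.
\begin{enumerate}
\item[(a)] If $J_v(0)\geq-1$, then for $0<\sigma\leq1$,
\[
\nu^{-1}\sinh(\nu\sigma)\,J_v'(0)\leq J_v(\sigma)-J_v(0)+o(1).
\]
\item[(b)] If $v\leq K\log T$ for $\sigma\geq1$, then for bounded $\sigma\geq0$,
\[
J_v'(0)\leq-\nu J_v(0)+o(1),\qquad J_v(\sigma)\leq e^{-\nu\sigma}J_v(0)+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $\omega''=-\nu^2\omega$. At both endpoints $\omega=0$ and $|\omega'|=\nu^2/2$. Integrating $\Delta v\geq0$ against $\omega$ gives, in the sense of distributions,
\[
J_v''-\nu^2J_v\geq-\nu^2G,\qquad G(\sigma):=K\log T+K\log^+(1/\sigma).
\]
For $\sigma\leq1$ it follows that
\[
J_v(\sigma)\geq J_v(0)\cosh\nu\sigma+J_v'(0)\,\nu^{-1}\sinh\nu\sigma-O(\nu^2\log T).
\]
This proves (a).

In case (b) we have $\big(e^{-\nu\sigma}(J_v'+\nu J_v)\big)'\geq-\nu^2Ge^{-\nu\sigma}$ for all $\sigma>0$. Hence
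\[
J_v'(\sigma)+\nu J_v(\sigma)\leq\nu^2\int_\sigma^\infty G(u)e^{-\nu(u-\sigma)}du\ll\nu\log T ,
\]
since otherwise $J_v'+\nu J_v$ would grow exponentially and $J_v$ would not be bounded above. Both claims follow.
\end{proof}

Suppose that $v=\log\|f\|$ for a holomorphic vector function $f\not\equiv0$. Then
\begin{equation}\label{fatou}
J_v'(0)\geq\langle\partial_\sigma v(it)\rangle .
\end{equation}
Indeed, equality holds if $f$ has no zero on the segment $\sigma=0$. A zero $it_j$ adds a multiple of $\log|z-it_j|$ to $v$. This term increases with $\sigma$, and its $\sigma$-derivative at $\sigma=0$ vanishes for $t\neq t_j$.

\subsection{Correlations of lengths}

Fix $h\geq100$ and $\eta>0$ with $\eta h\leq1/40$. Put
\[
C:=T^\eta,\qquad L:=C^h,\qquad\sigma_0:=1/\log C .
\]
Implied constants may now depend on $h$, but not on $\eta$ once $T$ is large.

Fix a smooth $w\geq0$ supported in $[1,2]$ with integral $1$. Fix also an integrable $k\geq0$ such that $k\geq1$ on $[0,1]$ and $\int k(t)e^{itu}dt=0$ for $|u|\geq2$. Define
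\[
\|f\|_*^2:=\sum_{\sigma\in\{0,\sigma_0\}}\frac1H\int_\bR\|f(\sigma+it)\|^2\,k\Big(\frac{t-T_0}{H}\Big)dt .
\]
For this norm, $n^{-2z}$ and $n'^{-2z}$ are orthogonal unless $|\log(n/n')|\leq1/H$.

Let $\cX_0:=\{x\in\cX:c_x\leq2L\}$. For $x,x'\in\cX_0$ write $x\sim x'$ if there are integers $m,m'\in[L,2L]$ with
\begin{equation}\label{sim}
\Big|\log\frac{c_x}{c_{x'}}-\log\frac m{m'}\Big|\leq\frac1H .
\end{equation}
In that case $c_x\asymp c_{x'}$, and the ratio $m/m'$ is unique. For $\cS\subset\cX_0$ and $y\in\cX$ put
\[
f_m(z):=\sum_{x\in\cS}\frac{b(x)e(-m\xi_x)}{c_x}\Big(\frac{m}{c_x}\Big)^{2z},\qquad
F_y^{\cS}(z):=\frac1L\sum_mw\Big(\frac mL\Big)e(m\xi_y)f_m(z).
\]
In this subsection and the next, $b$ may be replaced by $b_W$.

\begin{lem}\label{meansq}
We have
\begin{equation}\label{bessel}
\sum_{c_y\leq C^2}\|F_y^\cS\|_*^2\ll\frac1L\sum_{L\leq m\leq2L}\|f_m\|_*^2\ll1+\sum_{x\in\cS}c_x^{-2}.
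\end{equation}
For every $y$ and every $1\leq g\leq L$ we also have
\begin{equation}\label{corr}
\|F_y^\cS\|_*^2\ll\frac{L^{o(1)}}{g}+\frac g{L^2}\sum_{x,x'\in\cS,\ x\sim x'}c_x^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Note that $(m/c_x)^{2\sigma}\ll1$ for $0\leq\sigma\leq\sigma_0$. The first inequality in \eqref{bessel} is the large sieve, by \eqref{spacing} and $C^4\leq L$.

For the second, remove the factor $m^{2z}$ and majorize the sum over $m$ by a Fej\'er weight. We get the bound $O(\sum c_x^{-2})$, where the sum is over pairs $x,x'\in\cS$ such that $|\log(c_x/c_{x'})|\leq1/H$ and $\xi_x-\xi_{x'}$ is within $1/L$ of an integer. The pairs $x=x'$ give the sum in \eqref{bessel}. The other pairs with $c_x\asymp X$ have representatives with $|x|\asymp X$ and $|x-x'|\ll X/L$. By Lemma \ref{pairs} they contribute $O(X^2/L^2)$. The sum of this over dyadic $X\ll L$ is $O(1)$.

For \eqref{corr}, expand the square as a sum over $m,m'$. For each $m$, at most $L^{1+o(1)}/g$ values of $m'$ have $\gcd(m,m')>g$. Bound the inner product of $f_m$ and $f_{m'}$ by $\|f_m\|_*^2+\|f_{m'}\|_*^2$. By \eqref{bessel}, these pairs contribute at most $L^{o(1)}/g$. In the remaining terms, expand also over $x,x'$. Only solutions of \eqref{sim} survive. For given $x\sim x'$, at most $g$ such pairs $m,m'$ have $\gcd(m,m')\leq g$.
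\end{proof}

\subsection{An average of the functional equation}

Fix $y\in\cX$ with $C\leq c_y\leq C^2$ and $b(y)\neq0$. Consider the matrix with entries
\[
\frac1L\sum_mw\Big(\frac mL\Big)e\big(m(\xi_{x'}-\xi_x)\big),\qquad c_x,c_{x'}\leq L^{0.4}.
\]
By \eqref{spacing} and Poisson summation, it differs from the identity by less than any power of $1/L$. Inverting it, we find weights
\[
a(m)=L^{-1}w(m/L)\big(e(m\xi_y)+O(L^{-10})\big)
\]
such that $\hat a(\xi):=\sum_ma(m)e(-m\xi)$ satisfies
\begin{equation}\label{interp}
\hat a(\xi_y)=1,\qquad\hat a(\xi_x)=0\quad\text{for }x\neq y,\ c_x\leq L^{0.4}.
\end{equation}
Put
\[
A(z):=\frac{c_y^{1-2z}}{\|b(y)\|}\sum_ma(m)m^{2z}Z(m,z),\qquad
B^*(z):=\frac{c_y^{1+2z}}{\|b(y)\|}\sum_ma(m)Z(m,z),
\]
and $B(z):=\overline{B^*(\bar z)}$. By \eqref{fe},
\begin{equation}\label{AB}
A(z)=\Psi(z)B^*(-z),\qquad\|A(it)\|=\|B(it)\| .
\end{equation}

For $\sigma>1/2$, $A$ is an absolutely convergent sum of terms indexed by $(m,x)$. Call $P$ a \emph{truncation} of $A$ if it is the subsum over $c_x\leq2L$ or the subsum over $c_x\leq m$. For $\cS\subset\cX_0$ and $0\leq\sigma\leq\sigma_0$, the terms with $x\in\cS$ sum to
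\begin{equation}\label{PF}
\|b(y)\|^{-1}c_y^{1-2z}F_y^\cS(z)+O(L^{-5}).
\end{equation}

\begin{prop}\label{key}
There is an absolute constant $\varepsilon_0>0$ with the following property. If $T$ is large and a truncation $P$ satisfies $\|P\|_*\leq\varepsilon_0$, then $\langle\lambda_{\max}\rangle\geq\log C$.
\end{prop}

\begin{proof}
We call $n$ the \emph{index} of a term $n^{-2z}$. The term $(m,x)$ of $A$ has index $c_xc_y/m$. So all indices in $A-P$ exceed $C$.

\smallskip\noindent{\bf Step 1. Division by $B$.}
Let $\ell(z)$ be the component of $B(z)$ along the unit vector $b(y)/\|b(y)\|$, so that $|\ell|\leq\|B\|$. By \eqref{interp}, $\ell=1+\ell_1+\ell_2$. Here $\ell_1$ collects the $x$ with $L^{0.4}<c_x\leq LC^2$, and $\ell_2$ those with $c_x>LC^2$. The indices are $c_x/c_y$.

We have $\hat a(\xi)\ll(1+L\,\mathrm{dist}(\xi,\xi_y))^{-2}$ on $\bR/\bZ$. By \eqref{spacing}, for $\sigma\geq0$,
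\[
\ell_1(z)\ll c_y\sum_{X\leq LC^2\text{ dyadic}}X^{-1}(1+X^2/L)\ll C^4 .
\]
Write $P=P_1+P_2$, where $P_1$ collects the terms with $c_x\leq L^{0.7}$. By \eqref{PF} and \eqref{corr} with $g=L^{0.3}$, we have $\|P_1\|_*\ll C^2L^{-0.15+o(1)}$. As $L\geq C^{100}$, the Dirichlet polynomial
\[
\tilde P:=P_2+P_1(1-\ell_1+\ell_1^2)
\]
satisfies $\|\tilde P\|_*\leq\varepsilon_0+o(1)$. Now put
\[
R:=A-\ell\tilde P=(A-P)-P_2(\ell_1+\ell_2)-P_1\ell_1^3-P_1\ell_2(1-\ell_1+\ell_1^2).
\]
The indices in the last three products are $\gg L^{0.1}$, $\gg L^{0.2}C^{-4}$ and $\gg C^2$ respectively. So all indices in $R$ exceed $C$. By absolute convergence at $\sigma=1$,
\begin{equation}\label{right}
\|R(z)\|+\big\|B(z)-b(y)/\|b(y)\|\big\|\leq T^KC^{-2\sigma}\qquad(\sigma\geq1).
\end{equation}

\smallskip\noindent{\bf Step 2. Convexity.}
Write $J_A$ and $J_B$ for the means of $\log\|A\|$ and $\log\|B\|$, and put
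\[
v:=\log\max\big(\|C^{2z}R\|,\|B\|\big).
\]
All three functions are subharmonic, and Lemma \ref{convex} applies to them by \eqref{growth}. By \eqref{right}, part (b) applies to $v$ and to $\log\|B\|$.

For a large fixed $\sigma$ we have $J_B(\sigma)=o(1)$. So (b) gives
\begin{equation}\label{JB}
J_A(0)=J_B(0)\geq-o(1),\qquad J_B'(0)\leq o(1).
\end{equation}
On $\sigma=0$, \eqref{AB} gives $\|R\|\leq\|B\|(1+\|\tilde P\|)$. Thus $J_B(0)\leq J_v(0)\leq J_B(0)+O(\varepsilon_0)$. By (b),
\[
J_v(\sigma_0)\leq J_A(0)+O(\varepsilon_0).
\]
On $\sigma=\sigma_0$ we have $|C^{2z}|=e^2$, and so
\[
\|A\|\leq\|R\|+\|B\|\,\|\tilde P\|\leq e^v\big(e^{-2}+\|\tilde P\|\big).
\]
Therefore $J_A(\sigma_0)\leq J_A(0)-2+O(\varepsilon_0)$, with an absolute implied constant. If $\varepsilon_0$ is small, (a) gives
\begin{equation}\label{JA}
J_A'(0)\leq-\tfrac32\log C .
\end{equation}

\smallskip\noindent{\bf Step 3. The time delay.}
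Differentiate \eqref{AB} in $\sigma$ at a point $it$ where $B\neq0$. With the unit vector $u=B^*(-it)/\|B(it)\|$, we get
\[
\partial_\sigma\log\|A\|+\partial_\sigma\log\|B\|=-\bar u^{\,t}Q(t)u\geq-\lambda_{\max}(t).
\]
By \eqref{fatou}, $\langle\lambda_{\max}\rangle\geq-J_A'(0)-J_B'(0)$. Now use \eqref{JB} and \eqref{JA}.
\end{proof}

\subsection{Proof of Theorem \ref{delay}}

For (1), take $v=\log\|\Psi\|$ with the operator norm. We have $\Psi(\sigma+it)=\Psi(it)(I-\sigma Q(t)+O_t(\sigma^2))$, locally uniformly in $t$. Hence $J_v(0)=0$ and $J_v'(0)=-\langle\lambda_{\min}\rangle$. Lemma \ref{selberg} and the concavity of the logarithm give $J_v(1/4)\leq O(\log\log T)$. So (1) follows from Lemma \ref{convex}(a).

For (2), by Proposition \ref{key} it suffices to find, for each $T_0$, some $y$ and a truncation with $\|P\|_*\leq\varepsilon_0$.

Call $x\in\cX_0$ \emph{heavy} if more than $L^2C^{-10}$ elements $x'$ satisfy $x'\sim x$. A heavy $x$ has $c_x\gg LC^{-5}$. Let $\theta$ be the maximum over $X$ of
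\[
X^{-2}\#\{x\text{ heavy}:X\leq c_x<2X\}.
\]
If $\cS$ is the set of elements which are not heavy, then \eqref{corr} with $g=C^5$ gives $c_y^2\|F_y^\cS\|_*^2\ll C^{-1+o(1)}$ for all $c_y\leq C^2$. If $\cS$ is the set of heavy elements, then \eqref{bessel} gives $\sum_y\|F_y^\cS\|_*^2\ll1+\theta\log C$. On the other hand, $\sum_{C\leq c_y\leq C^2}c_y^{-2}\gg\log C$. So for some $y$ in this range, the truncation at $c_x\leq2L$ satisfies
\[
\|P\|_*^2\ll\theta+o(1).
\]
It is therefore enough to show that $\theta<\theta_0$, where $\theta_0>0$ depends only on $\Gam$ and $h$. We do this in the first two cases below, and bound $P$ directly in the third.

\medskip\noindent{\bf (i) The case of $k_\Gam\neq\bQ$.}
Take $h=100$. We first prove the following assertion.

\smallskip\noindent
$(*)$ \emph{Let $\bF\subset\bR$ be a field not containing $k_\Gam$. There is a finite set $\mathcal R\subset\bR\setminus\bF$ of cross ratios of cusps, independent of $\eta$, with the following property. If $T$ is large and $\theta\geq\theta_0$, then some element of $\mathcal R$ is within $O(L^2/H)$ of a rational number of height $O(L^{16})$.}

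\smallskip
Suppose that at least $\theta_0X^2$ heavy $x$ have $X\leq c_x<2X$. Choose among them a maximal family for which the sets $\{x':x'\sim x\}$ are disjoint. It has $O(C^{10})$ members. Each of our heavy elements has a neighbour in common with some member. This divides them into $O(C^{10})$ classes. Within one class, the ratio of two values $c_x$ is within $O(1/H)$ of a rational number of height at most $(2L)^4$.

Let $Y$ be a large constant, and put
\[
g_x:=\begin{pmatrix}1&\xi_x\\0&1\end{pmatrix}\begin{pmatrix}1/Y&0\\0&Y\end{pmatrix}.
\]
Then $|g_x^{-1}\be|=Y$ and $|g_x^{-1}x|=c_x/Y$. Consider the $\xi$ for which $\xi+i/Y^2$ lies above height $K$ in some cusp. They are covered by intervals of length $O(1/(c_uY\sqrt K))$ about the points $\xi_u$ with $c_u\ll Y/\sqrt K$. By \eqref{spacing}, these intervals contain $O(X^2/K+Y^2)$ of the $\xi_x$.

Choose $K$ in terms of $\theta_0$. For half of our $x$ there is then $\gam\in\Gam$ such that $\gam^{-1}g_x$ lies in a compact set independent of $Y$. Put $(u,v):=(\gam^{-1}\be,\gam^{-1}x)$. We obtain $\gg X^2$ distinct pairs in $\Lam^2$ with
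\[
|u|\ll Y,\qquad|v|\ll X/Y,\qquad u\wedge v=c_x .
\]
Each pair carries the class of its $x$.

By H\"older's inequality, there are $\gg Y^8$ quadruples $(u_1,\dots,u_4)$ for which $\gg(X/Y)^2$ vectors $v$ are paired with all four $u_i$. These implied constants do not depend on $Y$. By Lemma \ref{cross}, we can fix $Y$ so that one such quadruple must have distinct directions and a cross ratio $\alpha\notin\bF$. There are finitely many possible $\alpha$, and they form the set $\mathcal R$.

For large $T$, $(X/Y)^2$ is much larger than $C^{40}$. So there are $v'\neq\pm v$ such that $(u_i,v)$ and $(u_i,v')$ have the same class for each $i$. Put $r_i:=(u_i\wedge v)/(u_i\wedge v')$. Then
\[
r_i-r_j=\pm\frac{(u_i\wedge u_j)(v\wedge v')}{(u_i\wedge v')(u_j\wedge v')},
\]
with a sign independent of $i,j$. So the $r_i$ have cross ratio $\alpha$, and $|r_i-r_j|\gg L^{-2}$. Replacing each $r_i$ by its rational approximation proves $(*)$.

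Suppose that $k_\Gam$ is a number field. Take $\bF=\bQ$ and $\eta=1/4000$, so that $T=L^{40}$. The elements of $\mathcal R$ are algebraic irrationals, and $L^2/H\leq L^{-37}$. Roth's theorem excludes the approximation in $(*)$ for all large $T$.

Suppose that $k_\Gam$ is not a number field. Pick an irrational $\beta\in k_\Gam$. Let $q_j$ be the denominators of its convergents, and put $T_j:=q_j^{10}$. Any rational number within $O(T_j^{-1/2})$ of $\beta$ has height $\gg T_j^{1/10}$.

Fix a non-principal ultrafilter on the indices $j$. Let $\bF$ be the set of $\alpha\in\bR$ for which there are rationals $\alpha_j$ of height $T_j^{o(1)}$ with $\alpha-\alpha_j=O(T_j^{-1/2})$, both along the ultrafilter. Then $\bF$ is a field and $\beta\notin\bF$. The set $\mathcal R$ is finite and disjoint from $\bF$. So there is $\eta'>0$ such that, for infinitely many $j$, no element of $\mathcal R$ is within $T_j^{-1/2}$ of a rational number of height at most $T_j^{\eta'}$. Choose $\eta\leq1/4000$ with $1600\eta<\eta'$. Then $(*)$ gives $\theta<\theta_0$ for infinitely many $T=T_j$.

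\medskip\noindent{\bf (ii) The case of non-arithmetic $\Gam$ with $k_\Gam=\bQ$.}
A vector $x\in\Lam$ is obtained from some $x_\fa$ by applying $O(\log(2+|x|))$ elements of $\Gam$, each of which is one of finitely many generators or a power of one of finitely many parabolic elements. The squares of the entries of these elements are rational with bounded denominators. So, for a fixed integer $D$, the numbers $c_x^2$ with $x\in\cX_0$ lie in $\bZ[1/D]$ and have height $L^{O(1)}$. If $\eta h$ is small enough, \eqref{sim} therefore forces $c_x/c_{x'}=m/m'$.

Let $c_x\gg LC^{-5}$ and $x'\sim x$. Write $c_x/c_{x'}=n/n'$ in lowest terms. Then $n\leq2L$, and the part of $n$ prime to $D$ divides the numerator of $c_x^2$. So there are $L^{o(1)}$ possibilities for $n$ when $x$ is given. For each of them, $c_{x'}\in\rho\bZ$ with $\rho=c_x/n\gg C^{-5}$.

Take $h\geq\max(100,20/a)$, with $a$ as in Lemma \ref{progression}, and then take $\eta$ small. That lemma shows that $x$ has at most $L^{2-a+o(1)}<L^2C^{-10}$ neighbours. Thus $\theta=0$ for all large $T$.

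\medskip\noindent{\bf (iii) The case of arithmetic $\Gam$ not of congruence type.}
We use $b_W$ in place of $b$. Take any $y$ with $C\leq c_y\leq C^2$ and $b_W(y)\neq0$, and use the truncation $c_x\leq m$. As in \eqref{PF}, it suffices to show that the corresponding part of $F_y^{\cX_0}$ has squared norm $O(C^{-5}\log L)$. We may restrict $x$ to one of the finitely many sets $\mu\bZ^2_{\rm prim}$.

Write $x=\mu(d,c)^t$ and $c/m=r/s$ in lowest terms, so that $r\ll s$. The sum becomes $\sum\alpha(r,s)(\mu r/s)^{-2z}$, where
\[
\alpha(r,s)=\frac1L\sum_{x:\ r\mid c}\frac{b_W(x)}{c_x}\,e\Big(\frac{s(c\,\xi_y-d)}{r}\Big)\,w\Big(\frac{sc}{rL}\Big).
\]
Distinct fractions give orthogonal terms. So the squared norm is $\ll\sum\|\alpha(r,s)\|^2$.

If $s>C^5$, only $O(LC^{-5})$ values of $m$ contribute to $\alpha(r,s)$, because $s\mid m$. By the Cauchy--Schwarz inequality and \eqref{bessel}, these fractions give in total
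\[
\ll C^{-5}L^{-1}\sum_m\|f_m\|_*^2\ll C^{-5}\log L .
\]

There are $O(C^{10})$ fractions with $s\leq C^5$. The number $\xi_y$ is rational with denominator $O(C^2)$. So the exponential and the condition $r\mid c$ are periodic in $(d,c)$ with a period $q\ll C^7$, and together they are invariant under $U$. Lemma \ref{periodic} with $X=\mu rL/s\ll L$ gives $\alpha(r,s)\ll C^{14}L^{-a}$. These fractions contribute $O(C^{38}L^{-2a})$, which is $O(C^{-5})$ if $h\geq22/a$. This completes the proof. \qed

\section{Examples}

\subsection{The case of Hecke triangle groups}

Let $G_q$ be the triangle group of signature $(2,q,\infty)$. It has one cusp, covolume $\pi(1-2/q)$ and invariant trace field $\bQ(\cos(2\pi/q))$. For every $q\neq3,4,6$ and all large $T$, Theorem \ref{main} and \eqref{weyl} give
\[
N_{G_q}(T)\leq\frac{q-2}{4q}T^2-\frac{2+10^{-4}}{\pi}T\log T+O(T).
\]
For $q=3,4,6$ the coefficient of $T\log T$ is exactly $-2/\pi$.

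\subsection{The case of Fermat groups}

For a prime $p\geq5$, let $\Gam$ be the kernel of the map from $\Gam(2)$ onto $(\bZ/p\bZ)^2$. It uniformizes the Fermat curve of degree $p$ and has $3p$ cusps. No congruence quotient of $\Gam(2)$ has order $p$. So $\bar\Gam=\Gam(2)$, which has three cusps, and $W\neq0$. Case (iii) gives \eqref{gap} for all large $T$, although $\Gam$ is arithmetic.

\subsection{The case of cycloidal groups}

A subgroup of finite index in $\SL(\bZ)$ with a single cusp is of congruence type, so it satisfies \eqref{asym}. Infinitely many of these groups are not congruence subgroups (see \cite{Ve}). Thus ``of congruence type'' cannot be replaced by ``congruence'' in Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{Bo} N. Bogachev, Proof of the positive trace gap conjecture, arXiv:2609.29033.
\bibitem{BLS} E. Bogomolny, F. Leyvraz and C. Schmit, Distribution of eigenvalues for the modular group, Comm. Math. Phys. 176 (1996).
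\bibitem{BF} C. Burrin and S. Fairchild, with J. Chaika, Pairs in discrete lattice orbits with applications to Veech surfaces, arXiv:2211.14621.
\bibitem{GL} S. Geninska and E. Leuzinger, A geometric characterization of arithmetic Fuchsian groups, Duke Math. J. 142 (2008).
\bibitem{GN} A. Gorodnik and A. Nevo, Counting lattice points, J. Reine Angew. Math. 663 (2012).
\bibitem{Ha} Y. Hashimoto, Correlations of multiplicities in length spectra for congruence subgroups, arXiv preprint (2012).
\bibitem{HJ} L. Hillairet and C. Judge, Hyperbolic triangles without embedded eigenvalues, Ann. of Math. 187 (2018).
\bibitem{Hu} M. N. Huxley, Scattering matrices for congruence subgroups, in: Modular Forms (Durham, 1983), Horwood, 1984.
\bibitem{Iw} H. Iwaniec, Spectral Methods of Automorphic Forms, 2nd ed., Amer. Math. Soc., 2002.
\bibitem{Ke} D. Kelmer, On distribution of poles of Eisenstein series and the length spectrum of hyperbolic manifolds, arXiv:1402.4780.
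\bibitem{Lu} W. Luo, Nonvanishing of $L$-values and the Weyl law, Ann. of Math. 154 (2001).
\bibitem{Ma} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.
\bibitem{Pe} M. Peter, The correlation between multiplicities of closed geodesics on the modular surface, Comm. Math. Phys. 225 (2002).
\bibitem{PS} R. Phillips and P. Sarnak, On cusp forms for co-finite subgroups of $PSL(2,\bR)$, Invent. Math. 80 (1985).
\bibitem{Se} A. Selberg, Remarks on the distribution of poles of Eisenstein series, in: Festschrift in honor of I. I. Piatetski-Shapiro, Part II, Weizmann, 1990.
\bibitem{Ta} K. Takeuchi, A characterization of arithmetic Fuchsian groups, J. Math. Soc. Japan 27 (1975).
\bibitem{Ve} A. B. Venkov, On essentially cuspidal noncongruence subgroups of $PSL(2,\bZ)$, J. Funct. Anal. 92 (1990).
\bibitem{Wo} S. Wolpert, Disappearance of cusp forms in special families, Ann. of Math. 139 (1994).
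\end{thebibliography}

\end{document}
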